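\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dv}{div}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Boh}{\mathcal O}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title{Edgeworth expansions of extreme eigenvalue distributions\\ for polynomials in interacting random matrices}
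\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=(X_1,\dots,X_d)$ be $n\times n$ Hermitian matrices with density proportional to $\exp(-n\Tr V(X))$, where $V$ is a strongly convex noncommutative polynomial with couplings of any size. Let $P$ be a self-adjoint noncommutative polynomial. Under a nondegeneracy condition at the top of the limiting spectrum, we prove that the distribution function of the $k$-th largest eigenvalue of $P(X)$ has a complete expansion in powers of $n^{-2/3}$. The leading term is the Tracy--Widom law, and each correction is obtained from it by a differential operator with polynomial coefficients. The condition holds on an open set of polynomials whose closure contains every polynomial with a soft edge. The proof uses measure-preserving flows and congruences to split an independent Gaussian matrix off $P(X)$.
\end{abstract}

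\tableofcontents

\section{Introduction}
An Edgeworth expansion describes, order by order, how a distribution at finite size differs from its limit. For the largest eigenvalue of a complex Hermitian random matrix the limit is usually the Tracy--Widom law \cite{TW}, and one would like to know whether the corrections are as universal as the limit. We study this question for a large class of unitarily invariant matrices with no explicit eigenvalue density. Let $X=(X_1,\dots,X_d)$ be $n\times n$ Hermitian matrices with law
\begin{equation}\label{model}
\frac1{Z_n}\exp\bigl(-n\Tr V(X)\bigr)\ud X_1\cdots\ud X_d,
\end{equation}
and let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $P(X)$. Here $V$ and $P$ are self-adjoint polynomials in $d$ noncommuting variables. If $V=\frac12\sum X_j^2$, then $P(X)$ is a polynomial in independent matrices from the Gaussian unitary ensemble (GUE).

When $d=1$ and $P=X_1$, the eigenvalues form a determinantal process. Choup \cite{Choup} computed corrections for the Gaussian and Laguerre weights. For these weights Bornemann \cite{B1,B2} found that the corrections are linear combinations of derivatives of the limit, with polynomial coefficients. He proved this through order ten and conjectured it in general. Liu, Mao and Zhang \cite{LMZ} used Riemann--Hilbert analysis to obtain a complete expansion for every one-cut regular polynomial potential. They showed that the first correction is a combination of $t^2F'(t)$ and $F''(t)$, where $F$ is the Tracy--Widom distribution function.

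With several matrices, most results concern larger scales. Haagerup and Thorbj\o rnsen \cite{HT} proved that $\lambda_1$ converges for polynomials in independent GUE matrices, and Parraud \cite{Par} expanded smooth linear statistics in powers of $n^{-2}$. Guionnet and Shlyakhtenko \cite{GS} and Jekel, Nikitopoulos and Parraud \cite{JNP} proved results of these kinds for classes of convex potentials. For independent Wigner matrices, the scale $n^{-2/3+o(1)}$ was reached for quadratic polynomials in \cite{FKN}, and bulk universality is treated in \cite{Bulk}. The closest result on edge fluctuations is due to Figalli and Guionnet \cite{FG}. They obtained the Tracy--Widom limit for the matrices of a weakly interacting model, and for polynomials in GUE matrices that are small perturbations of $X_1$. They also pointed out that it cannot hold for every polynomial.

This leaves two questions: which polynomials have a Tracy--Widom edge, and whether the expansion of \cite{LMZ} survives without orthogonal polynomials. We give a sufficient condition that is generic among soft edges, and we prove the complete expansion under it, in Bornemann's form at every order. Neither the interaction nor the nonlinearity is assumed small. To our knowledge, for a general polynomial in interacting matrices even the leading term is new. Apart from exactly solvable cases, the corrections appear to be new also for polynomials in independent GUE matrices.

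\section{Statement of main results}
\subsection{Edgeworth expansions at a regular edge}
\begin{assumption}\label{assV}
There is $\alpha\in(0,1]$ such that $X\mapsto\Tr V(X)-\frac\alpha2\sum_j\Tr X_j^2$ is convex on $d$-tuples of Hermitian matrices of every size.
\end{assumption}
An example is $\sum_jV_j(X_j)+\sum_{i<j}V_{ij}(X_i-X_j)$, with $V_j''\ge\alpha$ and arbitrary convex polynomials $V_{ij}$.

Under Assumption~\ref{assV} there is a unital $C^*$-algebra $\fA$ with a faithful tracial state $\tau$ and self-adjoint generators $x=(x_1,\dots,x_d)$ such that, for every polynomial $Q$,
\begin{equation}\label{strong}
n^{-1}\Tr Q(X)\to\tau(Q(x)),\qquad \|Q(X)\|\to\|Q(x)\|
\end{equation}
in probability; see Corollary~\ref{cor:strong}. Let $\mu_P$ be the spectral distribution of $P(x)$, and put
\[
b:=\max\spec P(x),\qquad H:=b-P.
\]

We let tensors act by $(a\otimes a')[R]:=aRa'$. The tensors $\partial_jP$ are defined by differentiating $P$ letter by letter, so that its derivative in the direction $v=(v_1,\dots,v_d)$ is $DP[v]=\sum_j\partial_jP[v_j]$. Let $\fB$ be the completion of $\fA\otimes\fA$ in the projective norm $\inf\sum\|a_i\|\|a_i'\|$. It is a Banach algebra under $(a\otimes a')(c\otimes c')=ac\otimes c'a'$.

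\begin{assumption}\label{assP}
There are $T_1,\dots,T_d,T',T''\in\fB$ such that
\begin{equation}\label{regular}
\sum_{j=1}^d\partial_jP(x)\,T_j+(H(x)\otimes1)\,T'+(1\otimes H(x))\,T''=1\otimes1 .
\end{equation}
\end{assumption}
We then call $P$ \emph{regular}. The condition says that every infinitesimal change of $H$ can be produced by moving $x$ and applying a congruence $H\mapsto MHM^*$.

Let $\mathbf K_{\mathrm{Ai}}$ be the operator with the Airy kernel. The distribution function of the $k$-th largest point of the Airy point process is
\begin{equation}\label{Fk}
F_k(t):=\sum_{i=0}^{k-1}\frac{(-1)^i}{i!}\,\partial_\xi^i\det(\mathbf I-\xi\mathbf K_{\mathrm{Ai}})_{L^2(t,\infty)}\Big|_{\xi=1}.
\end{equation}
In particular $F_1$ is the Tracy--Widom distribution function of the GUE.

\begin{theorem}\label{main}
Under Assumptions~\ref{assV} and~\ref{assP} there is $\kappa>0$ such that
\begin{equation}\label{kappa}
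\mu_P([b-\delta,b])=\frac2{3\pi}(\kappa\delta)^{3/2}(1+o(1)),\qquad\delta\downarrow0.
\end{equation}
There are differential operators $\cD_j=\sum_{i\ge1}q_{ji}(t)\partial_t^i$ of finite order, with polynomial coefficients depending only on $V$ and $P$, such that for all fixed $k,m\ge1$
\begin{equation}\label{expansion}
\PP\Bigl(\lambda_k\le b+\frac t{\kappa n^{2/3}}\Bigr)=F_k(t)+\sum_{j=1}^m(\cD_jF_k)(t)\,n^{-\frac{2j}3}+\Boh\bigl(n^{-\frac{2(m+1)}3}\bigr),
\end{equation}
uniformly for $t$ in compact sets. For some constants $c_1,c_2$,
\begin{equation}\label{first}
\cD_1=c_1t^2\partial_t+c_2\partial_t^2 .
\end{equation}
\end{theorem}
The smallest eigenvalues are covered by replacing $P$ with $-P$. The first correction has the same two terms as in \cite{LMZ}. We do not obtain closed formulas for $c_1$ and $c_2$ in general.

\subsection{Polynomials with a regular edge}
A \emph{ground state} of $P$ is a state $\varphi$ on $\fA$ with $\varphi(P(x))=b$. We call the edge \emph{simple} if there is only one ground state. We call it \emph{soft} if $\varphi(DP[h](x))\ne0$ for some ground state $\varphi$ and some tuple $h$ of self-adjoint polynomials. This means that the edge moves to first order under some deformation of $x$. Taking $h=X$ shows that a nonconstant homogeneous polynomial with $b\ne0$ has a soft edge.

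Fix any $\Lambda>\max_j\|x_j\|$. For $P=\sum_wc_ww$, a sum over words, put $\|P\|_\Lambda:=\sum_w|c_w|\Lambda^{\deg w}$.

\begin{theorem}\label{criterion}
Let $V$ satisfy Assumption~\ref{assV}.
\begin{itemize}
\item[\rm(a)] If the edge of $P$ is simple and soft, then $P$ is regular.
\item[\rm(b)] The regular polynomials form an open set for $\|\cdot\|_\Lambda$. Its closure contains every polynomial with a soft edge.
\item[\rm(c)] Let $Q$ be any polynomial in $X_2,\dots,X_d$. Then $X_1+Q$ is regular if $Q=Q^*$, and $QX_1Q^*$ is regular if its edge $b$ is nonzero.
\end{itemize}
\end{theorem}
Neither hypothesis in (a) can be dropped. Let $G$ be a GUE matrix. The edge of $G^2$ is soft with two ground states, and the limit law is that of the maximum of two independent Tracy--Widom variables. The edge of $-G^2$ is simple but not soft, and $\lambda_1$ is of order $n^{-2}$.

\paragraph{About the proof and organization of the paper}
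The event in \eqref{expansion} depends only on the number of negative eigenvalues of $H+\eps$, where $\eps=t/(\kappa n^{2/3})$. Its probability is unchanged by congruences and by measure-preserving changes of variables. The main step, Proposition~\ref{component}, uses these two operations to bring $H+\eps$ to the form $H'(X)+sG$, up to any power of $s$, with $G$ an independent GUE matrix. Given $X$, this matrix is determinantal. We take $s$ to be a small negative power of $n$, expand, and average over $X$. The coefficients then depend on $s$, but the original probability does not, and this forces them to converge.

The use of a Gaussian component to prove universality goes back to Johansson \cite{Joh}, and its approximate extraction to the reverse heat flow of \cite{EPRSY}. Section~\ref{sec:prel} treats the determinantal part, with Virasoro identities in the spirit of \cite{ASvM}. Section~\ref{sec:global} supplies the global estimates needed for the averaging. It uses Langevin dynamics, as do \cite{GS,JNP}, and the polynomial method of \cite{CGTV}. Both theorems are proved in Section~\ref{sec:proofs}.

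\paragraph{Notation}
\begin{itemize}
\item $\|\cdot\|$ is the operator norm, maximized over a tuple. For a tuple, $|X|^2:=\sum_j\Tr X_j^*X_j$; gradients and Lipschitz constants refer to this norm unless stated otherwise. We write $\tr:=n^{-1}\Tr$.
\item A GUE matrix has density proportional to $\exp(-n\Tr G^2/2)$.
\item An event holds \emph{with exponential probability} (w.e.p.) if its complement has probability at most $Ce^{-cn}$. The constants $c,C>0$ never depend on $n$.
\end{itemize}

\section{Preliminaries}\label{sec:prel}
\subsection{Linear identities for the Airy determinant}
Let $\Gamma_+$ consist of the rays $\{|\zeta|\ge1,\ \arg\zeta=\pm\pi/3\}$ and the segment joining their endpoints. Define $\Gamma_-$ in the same way with the angles $\pm4\pi/5$. Both are oriented upwards. For $g_\pm\in L^1(\Gamma_\pm)$ and $|\xi|\le2$, set
\begin{equation}\label{gas}
\cZ(g_+,g_-):=\sum_{r\ge0}\frac{(-\xi)^r}{r!^2}\int_{\Gamma_+^r}\int_{\Gamma_-^r}\det\Bigl[\frac1{z_i-w_j}\Bigr]^2\prod_{i=1}^r\frac{g_+(z_i)g_-(w_i)\ud w_i\ud z_i}{(2\pi\ii)^2}.
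\end{equation}
By Hadamard's inequality, $\cZ$ is entire on $L^1\times L^1$ and bounded on bounded sets. It equals $\det(\mathbf I-\xi\mathbf K)_{L^2(0,\infty)}$ for the kernel
\begin{equation}\label{kernel}
K(u,v)=\frac1{(2\pi\ii)^2}\int_{\Gamma_+}\int_{\Gamma_-}\frac{g_+(z)g_-(w)e^{-uz+vw}}{z-w}\ud w\ud z.
\end{equation}
To see this, integrate out the real variables in the Fredholm series and symmetrize in the $w_i$.

Put $p_j:=\sum_i(z_i^j-w_i^j)$, so that $p_0=0$. For a polynomial $Q$ in $p_1,p_2,\dots$, let $\av Q$ be the series \eqref{gas} with $g_\pm(\zeta)=e^{\pm(\zeta^3/3-t\zeta)}$ and with $Q$ inserted in the integrand. Then $\av1=\det(\mathbf I-\xi\mathbf K_{\mathrm{Ai}})_{L^2(t,\infty)}$.

\begin{proposition}\label{virasoro}
Let $Q\neq1$ be a monomial in $p_1,p_2,\dots$. Then $\av Q$ is a finite sum $\sum_{i\ge1}q_i(t)\partial_t^i\av1$, with polynomials $q_i$ independent of $\xi$. If $Q$ has an odd number of factors with even index, then $\av Q=0$.
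\end{proposition}
\begin{proof}
For $l\ge-1$, integrate by parts along the vector field $\sum_i(z_i^{l+1}\partial_{z_i}+w_i^{l+1}\partial_{w_i})$. By Cauchy's product formula for the determinant, the divergence of the field and the logarithmic derivative of the squared determinant add up to $\sum_{i+j=l}p_ip_j$. Hence, for every $Q$,
\begin{equation}\label{loop}
\Bigl\langle\Bigl(p_{l+3}-tp_{l+1}+\sum_{i+j=l}p_ip_j\Bigr)Q+\sum_{j\ge1}jp_{j+l}\frac{\partial Q}{\partial p_j}\Bigr\rangle=0 .
\end{equation}
Give $p_j$ weight $j$. Then \eqref{loop} expresses the bracket of any monomial with a factor $p_j$, $j\ge2$, through nonconstant monomials of smaller weight. Induction reduces the first claim to $\av{p_1^i}=(-\partial_t)^i\av1$. For the second claim, deform $\Gamma_-$ to $-\Gamma_+$ and substitute $(z,w)\mapsto(-w,-z)$. This sends $p_j$ to $(-1)^{j+1}p_j$ and preserves everything else.
\end{proof}
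The following cases of \eqref{loop} will give the first correction:
\begin{equation}\label{low}
\begin{gathered}
\av{p_3}=t\av{p_1},\qquad\av{p_5}=t^2\av{p_1}-\av{p_1^2},\qquad\av{p_2^2}=-2\av{p_1},\\
\av{p_2p_4}=-4t\av{p_1},\qquad\av{p_4^2}=-8t^2\av{p_1}+4\av{p_1^2}.
\end{gathered}
\end{equation}

\subsection{Expansion for the GUE with an external source}
Let $A$ be a deterministic Hermitian matrix, $z_0>\max\spec A$, $\omega>0$ and $t\in\mathbb R$. Put $S(z):=z^2/2+\tr\log(z-A)$ and write
\[
\Sigma(\zeta):=n\bigl(S(z_0+\omega n^{-1/3}\zeta)-S(z_0)\bigr)=\frac{\zeta^3}3-t\zeta+\sum_{j\ge1}\theta_j\zeta^j
\]
near $\zeta=0$. In terms of $g_j:=\tr(z_0-A)^{-j}$,
\begin{equation}\label{theta}
\begin{aligned}
\theta_1&=t+\omega n^{2/3}(z_0+g_1),&\qquad\theta_2&=\tfrac12\omega^2n^{1/3}(1-g_2),\\
\theta_3&=\tfrac13(\omega^3g_3-1),&\theta_j&=\tfrac{(-1)^{j+1}}j\,\omega^jn^{1-j/3}g_j\quad(j\ge4).
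\end{aligned}
\end{equation}

\begin{proposition}\label{source}
Fix $J\ge1$ and $t_0>0$, and let $\gamma>0$ be sufficiently small. Suppose that $|t|\le t_0$, that $|\theta_1|,|\theta_2|,|\theta_3|\le\gamma$, and that $\omega n^{-1/3}\le\gamma(z_0-\max\spec A)$. Let $\mathcal N$ be the number of positive eigenvalues of $A+G$, where $G$ is a GUE matrix. Then, for $|\xi|\le2$,
\begin{equation}\label{sourceexp}
\E(1-\xi)^{\mathcal N}=\sum_{i=0}^{J-1}\frac1{i!}\Bigl\langle\Bigl(\sum_{j=1}^{J+2}\theta_jp_j\Bigr)^i\Bigr\rangle+\Boh(\gamma^J),
\end{equation}
with a constant depending only on $J$ and $t_0$.
\end{proposition}
\begin{proof}
By \cite{BH,Joh}, the eigenvalues of $A+G$ are determinantal with kernel
\[
\frac n{(2\pi\ii)^2}\int\!\!\oint\frac{e^{n(S(z)-S(w))-nuz+nvw}}{z-w}\ud w\ud z .
\]
Here $w$ encircles $\spec A$ counterclockwise, and $z$ runs up a vertical line to the right of that contour. After rescaling, the Gaussian factors allow us to deform the contours to $\Gamma_\pm$. Up to conjugation and a dilation of $(u,v)$ this gives \eqref{kernel}, so $\E(1-\xi)^{\mathcal N}=\cZ(e^\Sigma,e^{-\Sigma})$.

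Let $\delta_i\le\gamma$ be the eigenvalues of $\omega n^{-1/3}(z_0-A)^{-1}$. Then $\sum\delta_i^3=1+3\theta_3$, so $|\theta_j|\le\gamma^{j-3}$ for $j\ge4$. With $f(v):=\log(1+v)-v+v^2/2$, we have
\[
\Sigma(\zeta)=(\theta_1-t)\zeta+\theta_2\zeta^2+\sum_if(\delta_i\zeta),\qquad
\frac{\mathrm d}{\mathrm dr}\operatorname{Re}f(re^{\ii\phi})=\frac{r^2(\cos3\phi+r\cos2\phi)}{|1+re^{\ii\phi}|^2}.
\]
Both cosines are negative at $\phi=\pm\pi/3$ and positive at $\phi=\pm4\pi/5$. On the rays of $\Gamma_\pm$ we therefore have $\mp\operatorname{Re}f(\delta_i\zeta)\ge c\min(|\delta_i\zeta|^3,|\delta_i\zeta|^2)\ge c\delta_i^3|\zeta|^2$. Hence $|e^{\pm\Sigma}|\le Ce^{-c|\zeta|^2}$ on $\Gamma_\pm$.

Put $\Theta(\zeta):=\sum_{j\le J+2}\theta_j\zeta^j$. For $|\zeta|\le\gamma^{-1/4}$ we have $\Theta=\Boh(\gamma(1+|\zeta|)^4)$, and the omitted terms sum to $\Boh(\gamma^J|\zeta|^{J+3})$. The rest of the contours is negligible by the Gaussian bound. Thus
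\[
e^{\pm\Sigma}=e^{\pm(\zeta^3/3-t\zeta)}\sum_{i<J}\frac{(\pm\Theta)^i}{i!}+\Boh(\gamma^J)\qquad\text{in }L^1(\Gamma_\pm).
\]
Now apply Taylor's formula to $\cZ$, noting that $\sum_i(\Theta(z_i)-\Theta(w_i))=\sum_{j\le J+2}\theta_jp_j$.
\end{proof}

\paragraph{Example}
For the GUE itself take $A=-(2+tn^{-2/3})I$, $z_0-A=I$ and $\omega=1$. Then $\theta_1=\theta_2=\theta_3=0$. By \eqref{low}, the coefficient of $n^{-2/3}$ at $\xi=1$ is
\[
\tfrac1{32}\av{p_4^2}+\tfrac15\av{p_5}=\tfrac1{20}t^2F_1'-\tfrac3{40}F_1'',
\]
in agreement with \cite{B1,LMZ}.

\section{Asymptotic analysis of the convex model}\label{sec:global}
Only Assumption~\ref{assV} is used in this section.

\subsection{Langevin dynamics}
For $\sigma\in[0,1]$, let $D_\sigma(Y):=(1-\sigma)Y+\sigma\nabla\Tr V(Y)$. This polynomial map has a symmetric derivative $D_\sigma'\ge\alpha$. Let $B$ be a two-sided Brownian motion on Hermitian $d$-tuples, with variance $2|t|/n$ in each orthonormal coordinate. Consider
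\begin{equation}\label{langevin}
\mathrm dY=-D_\sigma(Y)\ud t+\mathrm dB,\qquad Y(-L)=0.
\end{equation}
For $\sigma=1$ the invariant law is \eqref{model}. Constants below are uniform in $\sigma$, $L$ and $t$.

By convexity the solution is global, and two solutions with the same noise approach each other in $|\cdot|$ at rate $e^{-\alpha t}$. Likewise, adding a path $h$ to the noise moves $Y(t)$ by at most $(2\alpha)^{-1/2}\|\dot h\|_{L^2}$. Gaussian concentration gives, for $1$-Lipschitz $f$,
\begin{equation}\label{conc}
\PP(|f(Y)-\E f(Y)|>u)\le2e^{-\alpha nu^2/2}.
\end{equation}
This holds for $Y=Y(t)$ and, letting $L\to\infty$, for $Y=X$. When a function is Lipschitz only on a set of exponential probability, we apply \eqref{conc} to a Lipschitz extension.

It\^o's formula gives $\E|Y(t)|^2\le Cn$. By unitary invariance, each $\E Y_j(t)$ is thus a bounded multiple of $I$. Apply \eqref{conc} to $v^*Y_jv$, for $v$ in a $\frac14$-net of the unit sphere with at most $9^{2n}$ points. We obtain a constant $R_0$ such that
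\begin{equation}\label{apriori}
\PP(\|X\|>R_0+u)\le Ce^{-cn(1+u^2)},\qquad\sup_{r\in[t,t+1]}\|Y(r)\|\le R_0\quad\text{w.e.p.}
\end{equation}
For the supremum we use a fine time grid, and the fact that w.e.p.\ $B$ oscillates by at most $C\sqrt\delta$ in $\|\cdot\|$ on an interval of fixed length $\delta$.

\subsection{Contraction in the operator norm}
\begin{lemma}\label{contraction}
There is $T>0$ with the following property. Let $t_1\ge-L$, and let $A$ be a Hermitian tuple determined by the increments of the noise up to time $t_1$. Then the solution of $\dot w=-D_\sigma'(Y)w$, $w(t_1)=A$, satisfies $\|w(t_1+T)\|\le\frac14\|A\|$ w.e.p., uniformly in $\sigma$, $t_1$ and $A$.
\end{lemma}
\begin{proof}
Take $t_1=0$ and $\|A\|=1$. We claim that, for all $T,\delta>0$,
\begin{equation}\label{LY}
\|w(T)\|\le C_*(e^{-\alpha T}+\beta)\quad\text{w.e.p.},\qquad\beta:=\delta+C_{T,\delta}\,n^{-1/2}|A|,
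\end{equation}
where $C_*$ does not depend on $T$ or $\delta$. This implies the lemma. Indeed, choose $T_0$ and $\delta$ with $C_*(e^{-\alpha T_0}+\delta)\le\frac12$. Since $|w(t)|\le e^{-\alpha t}\sqrt{dn}$, we get $\|w((i+1)T_0)\|\le\frac12\|w(iT_0)\|+Ce^{-\alpha iT_0}$, and a fixed number of iterations suffices.

To prove \eqref{LY}, let $U$ be an independent Haar unitary. Let $Y^U,w^U$ be the solutions on $[0,T]$ with the same noise and with initial data $UY(0)U^*$, $UAU^*$. The law of the noise is invariant under conjugation. So the norms of $Y^U,w^U$ have, jointly with the past, the same law as those of $Y,w$. We condition on the past and on the noise. By Markov's inequality, an event that holds w.e.p.\ still does so conditionally, outside an exponentially unlikely set of conditions. We discard the $U$ for which $\sup_{[0,T]}\|Y^U\|>R_0$.

Fix $t\le T$ and a unit vector $v$. By Euler's scheme, $w^U_j(t)$ is within $\delta$ in norm of a linear combination of terms $QUA_iU^*Q'$. Here $Q,Q'$ are words in $UY(0)U^*$ and noise increments. The number of terms, their lengths and their coefficients are bounded in terms of $T$ and $\delta$. The Weingarten formula \cite{CS} writes
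\[
\E_U\|UA_iU^*Q'v\|^2=\E_U\Tr(vv^*Q'^*UA_i^2U^*Q')
\]
as a finite sum of weighted products of traces. Each summand is $\Boh(n)$ if each trace is estimated by $\Boh(n)$. Conjugated and unconjugated matrices never share a trace. Hence $vv^*$ and $A_i^2$ lie in different traces, which are $\Boh(1)$ and $\Boh(|A|^2)$. The expectation is therefore $\Boh(|A|^2/n)$. For suitable $C_{T,\delta}$, Chebyshev's inequality gives
\begin{equation}\label{median}
\PP_U\bigl(|v^*w_j^U(t)v|\le\beta\bigr)\ge\tfrac12 .
\end{equation}

Suppose now that w.e.p.\ $\|w^U(r)\|\le M(r)$ on $[0,t]$, where $M$ does not depend on $U$. Let $U,U'$ both satisfy this bound. We have $|Y^U(r)-Y^{U'}(r)|\le Ce^{-\alpha r}|U-U'|$. Thus $w^U-w^{U'}$ solves the linear equation for $w^U$ with a source of size at most $Ce^{-\alpha r}M(r)|U-U'|$. Since $D'_\sigma\ge\alpha$,
\[
|w^U(t)-w^{U'}(t)|\le C\ell(t)|U-U'|,\qquad\ell(t):=e^{-\alpha t}\Bigl(1+\int_0^tM(r)\ud r\Bigr).
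\]
Haar measure satisfies \eqref{conc} with a universal constant in place of $\alpha$ \cite[\S4.4]{AGZ}. Apply this to $v^*w_j^U(t)v$ for $v$ in the net, and use \eqref{median}. We find $\|w^U(t)\|\le C_0\ell(t)+2\beta$ w.e.p., with $C_0\ge1$ independent of $T$, $\delta$ and $M$.

Define $M$ by the integral equation $M=2C_0\ell+4\beta$. The last bound then reads $\|w^U(t)\|\le M(t)/2$. The function $e^{\alpha t}M(t)$ increases, and $\|w^U\|$ grows at most at a fixed exponential rate. So the hypothesis $\|w^U\|\le M$ extends from $[0,t]$ to $[0,t+c]$. It holds at $t=0$, and hence on $[0,T]$ after finitely many steps. Gronwall's inequality gives $e^{\alpha t}\ell(t)\le e^{2C_0/\alpha}(1+4\beta t)$, and \eqref{LY} follows.
\end{proof}

\subsection{Approximation by Gaussian polynomials}
A \emph{Gaussian polynomial} of degree at most $q$ is a finite sum of integrals $\int B_{j_1}(t_1)\cdots B_{j_r}(t_r)\ud\nu$ with $r\le q$. The $\nu$ are compactly supported complex measures independent of $n$. By the genus expansion, the expectation of a product of normalized traces of Gaussian polynomials is a polynomial in $n^{-2}$. Its degree is at most the total degree.

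\begin{proposition}\label{approx}
For every $q\ge1$ there is a tuple $\Phi_q$ of self-adjoint Gaussian polynomials of degree at most $Cq$ with the following property. For $n\ge Cq^3$ it can be coupled with $X$ so that
\[
(\E\|X-\Phi_q\|^p)^{1/p}\le e^{-q},\qquad1\le p\le\sqrt n .
\]
\end{proposition}
\begin{proof}
We allow complex $\sigma$ in \eqref{langevin}, and denote the solution by $Y^\sigma$. Let $\Omega$ be the $\delta$-neighbourhood of $[0,1]$ in $\mathbb C$. We first show that, for small $\delta$ and each $L\le\sqrt n$,
\begin{equation}\label{complex}
\sup_{\sigma\in\Omega}\ \sup_{t\in[-L,0]}\|Y^\sigma(t)\|\le R_0+1\quad\text{w.e.p.}
\end{equation}
Fix $\sigma\in\Omega$, and let $\sigma_0$ be the nearest point of $[0,1]$. As long as $\Delta:=Y^\sigma-Y^{\sigma_0}$ has norm at most one,
\[
\dot\Delta=-D'_{\sigma_0}(Y^{\sigma_0})\Delta+\Boh(\|\Delta\|^2+\delta).
\]
Suppose $\|\Delta(t)\|\le\eta$, and apply Lemma~\ref{contraction} to the real and imaginary parts of $\Delta(t)$. Then w.e.p.\ $\|\Delta(t+T)\|\le\eta/2+C_T(\eta^2+\delta)$. If we choose first $\eta$ and then $\delta$ small, this is at most $\eta$, and $\|\Delta\|\le\frac12$ on $[t,t+T]$. A union bound covers all time steps and all $\sigma$ in an $e^{-C\sqrt n}$-net of $\Omega$. Gronwall's inequality extends the bound to the other $\sigma$, which proves \eqref{complex}.

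Let $\psi$ map the unit disc conformally onto $\Omega$, with $\psi(0)=0$ and $\psi'(0)>0$. It is real on the real axis, and $\psi(\rho)=1$ for some $\rho<1$. Write $Y^{\psi(z)}(0)=\sum_i\Psi_{i,L}z^i$. Picard iteration around the linear equation $\sigma=0$ shows that $\Psi_{i,L}$ is a self-adjoint Gaussian polynomial of degree at most $C(i+1)$. It also gives, for every noise path,
\begin{equation}\label{crude}
\|\Psi_{i,L}\|\le\Bigl(C+C\sup_{[-L,0]}\|B\|\Bigr)^{C(i+1)}.
\end{equation}

Now work on the event \eqref{complex}, for both starting times $-L$ and $-\sqrt n$. Cauchy's estimate gives $\|\Psi_{i,\sqrt n}\|\le C$. For small $|\sigma|$, the map $Y\mapsto D_\sigma(Y)-Y$ is $\frac12$-Lipschitz in $\|\cdot\|$ on the ball of radius $R_0+1$. For such $\sigma$ the two solutions differ at time zero by at most $Ce^{-L/2}$. Hence $\|\Psi_{i,L}-\Psi_{i,\sqrt n}\|\le C^{i+1}e^{-L/2}$.

Let $X$ be the value at time zero of the solution with $\sigma=1$ started at time $-\sqrt n$ from an independent sample of \eqref{model}. It has law \eqref{model}, and w.e.p.\ it is within $e^{-c\sqrt n}$ of $\sum_i\Psi_{i,\sqrt n}\rho^i$. Put
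\[
\Phi_q:=\sum_{i\le C_1q}\Psi_{i,C_2q}\,\rho^i,
\]
with first $C_1$ and then $C_2$ large. Then $\|X-\Phi_q\|\le\frac12e^{-q}$ w.e.p. By \eqref{apriori}, \eqref{crude} and the Cauchy--Schwarz inequality, the exceptional event adds at most $(Cq)^{Cq}e^{-c\sqrt n}\le\frac12e^{-q}$ to the $L^p$ norm.
\end{proof}

\begin{corollary}\label{cor:strong}
The limits \eqref{strong} exist, and deviations of fixed size from them are exponentially unlikely.
\end{corollary}
\begin{proof}
Discretize the time variables in $\Phi_q$. This gives self-adjoint polynomials $\widetilde\Phi_q$ of degree at most $Cq$ in finitely many independent GUE matrices, with
\begin{equation}\label{discrete}
\PP(\|X-\widetilde\Phi_q\|\le3e^{-q})\to1.
\end{equation}
For $Q=Q^*$, the spectral distribution of $Q(\widetilde\Phi_q)$ converges, and by \cite{HT} its extreme eigenvalues converge to the ends of the limiting support. By \eqref{discrete}, the ordered eigenvalues of $Q(X)$ and $Q(\widetilde\Phi_q)$ differ by at most $Ce^{-q}$. Letting $q\to\infty$, both properties pass to $Q(X)$. Let $\fA$ be the $C^*$-algebra of the GNS representation of the limiting trace. Applying the above to $Q^*Q$ gives \eqref{strong}. The last assertion follows from \eqref{conc}.
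\end{proof}

\subsection{Trace series}\label{sec:series}
An \emph{alphabet} is a finite set of polynomials $a$ with $\|a(x)\|<1$. We require it to be closed under adjoints and to contain a nonzero multiple of each $X_j$. Put
\[
\cU:=\{X:\|a(X)\|<1\text{ for all letters }a\}.
\]
By Corollary~\ref{cor:strong}, $X\in\cU$ w.e.p. Let $G$ be one more Hermitian variable, and let $y$ be a scalar variable, which is evaluated at $n^{-2}$. A \emph{monomial} is an expression
\[
\mathfrak m=y^lw_0\tr(w_1)\cdots\tr(w_r),
\]
where the $w_i$ are words in the alphabet and $G$. Its length $|\mathfrak m|$ is the number of letters from the alphabet. A \emph{series} is a sum $\sum c_{\mathfrak m}\mathfrak m$ in which $l$, $r$ and the degree in $G$ are bounded, and $\sum|c_{\mathfrak m}|\varrho^{|\mathfrak m|}<\infty$ for some $\varrho>1$.

On $\cU\times\{\|G\|<3\}$ a series is smooth, bounded in $\|\cdot\|$ and Lipschitz in $|\cdot|$, uniformly in $n$. The last property follows by telescoping each word. A series $W$ without $G$ and $y$ defines $W(x)\in\fA$, with $\tau$ in place of $\tr$. By truncation, Corollary~\ref{cor:strong} extends to such series.

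\begin{proposition}\label{global}
Let $W=W^*,W_1,W_2,\dots$ be finitely many series without $G$ and $y$, and put $e_W:=\min\spec W(x)$. The following estimates are uniform when these series range over a bounded subset of a finite-dimensional space.
\begin{itemize}
\item[\rm(a)] Let $h_1,\dots,h_r$ be smooth functions. Let $\Pi$ be a fixed product of normalized traces of words in the $W_i$ and the $h_i(W)$, in which each $h_i$ occurs once. For each $m\ge1$,
\[
\E[\mathbf 1_\cU\Pi]=\sum_{g<m}\pi_gn^{-2g}+\Boh(\mathsf hn^{-2m}),\qquad\mathsf h:=\prod_i\|h_i\|_{C^{24m+2}},
\]
where the $\pi_g=\Boh(\mathsf h)$ are independent of $n$.
\item[\rm(b)] For $m\ge1$ and $0<\eta<1$,
\[
\PP(X\in\cU,\ \min\spec W(X)<e_W-\eta)\le C_m\,n^{1-2m}\eta^{-24m-2}.
\]
\item[\rm(c)] For small $\eta$, the spectral distribution of $W(x)$ gives mass at least $\eta^{7/4}$ to $[e_W,e_W+\eta]$.
\end{itemize}
\end{proposition}
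\begin{proof}
(a) Expand the $h_i$ in Chebyshev polynomials on a fixed interval containing $\spec W(X)$ for all $X\in\cU$. It suffices to treat Chebyshev polynomials of degree at most $q$, with $q^{24m}$ in place of $\mathsf h$. In that case $|\Pi|\le C$ on $\cU$.

For $\ell\ge q$, truncate all series at length $C\ell$. This turns $\Pi$ into a polynomial in normalized traces, of degree at most $C\ell^2$ in $X$ and with absolute coefficient sum at most $e^{C\ell^2}$. It differs from $\Pi$ by at most $e^{-\ell}$ on $\cU$. Remove the indicator using \eqref{apriori}, and replace $X$ by $\Phi_{C'\ell^2}$ using Proposition~\ref{approx}. We obtain a polynomial $f_\ell$ of degree at most $C\ell^4$ with
\[
|\E[\mathbf 1_\cU\Pi]-f_\ell(n^{-2})|\le Ce^{-\ell}\qquad\text{for all }n\ge C\ell^6 .
\]

If a polynomial $f$ of degree $p$ satisfies $|f(n^{-2})|\le1$ for all $n\ge n_0\ge16p^2$, then $|f|\le2$ on $[0,n_0^{-2}]$. Indeed, by the Markov brothers' inequality, the derivative of $f(v^2)$ on $[0,1/n_0]$ is at most $8p^2n_0$ times its supremum, and each $v$ is within $n_0^{-2}$ of some $1/n$.

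Apply this to $f_q$ and to $e^\ell(f_{\ell+1}-f_\ell)$. They are bounded on $[0,cq^{-16}]$ and $[0,c\ell^{-16}]$, respectively. By the same inequality, their $g$-th derivatives there are $\Boh(q^{24g})$ and $\Boh(\ell^{24g})$. Let $\pi_g$ be the sum of the $g$-th Taylor coefficients at zero of $f_q$ and of all $f_{\ell+1}-f_\ell$ with $\ell\ge q$. Then $\pi_g=\Boh(q^{24g})$. If $q\le n^{1/9}$, the claim follows by telescoping up to $\ell=\lfloor n^{1/9}\rfloor$ and using Taylor's formula. If $q>n^{1/9}$, it is trivial.

(b) Take a smooth $h\ge0$ that equals one below $e_W-\eta$ and zero above $e_W-\eta/2$. For fixed $W$ and $\eta$, $\E[\mathbf 1_\cU\tr h(W)]$ decays exponentially in $n$. So all its coefficients $\pi_g$ vanish, and (a) gives the bound.

(c) Truncate $W$ at length $C\log(1/\eta)$, replace the traces by their limits, and use \eqref{discrete} with $q=C'\log(1/\eta)$. This gives a self-adjoint polynomial in GUE matrices, of degree at most $C\log^2(1/\eta)$, within $\eta/4$ of $W(X)$ with probability tending to one. Let $\nu$ be its limiting spectral distribution, with left endpoint $e'$. It suffices to bound $\nu([e',e'+\eta/2])$ from below.

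A rescaled Chebyshev polynomial $h$ of degree $C\eta^{-1/2}\log(1/\eta)$ satisfies $h(e')=1$, $|h|\le1$ on this interval, and $|h|\le\eta$ on the rest of the support. A polynomial $Q$ of degree $p$ in any number of free semicircular variables obeys the Haagerup--Bo\.zejko inequality $\|Q\|^2\le(p+1)^3\tau(Q^*Q)$; see \cite{BS}. Therefore
\[
1\le C\eta^{-3/2}\log^9(1/\eta)\,\bigl(\nu([e',e'+\eta/2])+\eta^2\bigr),
\]
which proves (c).
\end{proof}

\section{Proofs of main results}\label{sec:proofs}
\subsection{Extraction of a Gaussian component}
Approximate the tensors in \eqref{regular} by polynomial tensors, keeping their names. We obtain an identity of polynomial tensors
\begin{equation}\label{almost}
\sum_j\partial_jP\,T_j+(H\otimes1)T'+(1\otimes H)T''=1\otimes1-\mathcal E,\qquad\mathcal E=\sum_ic_i\,a_i\otimes a_i',
\end{equation}
where the last sum is finite, $\sum|c_i|<1$ and $\|a_i(x)\|,\|a_i'(x)\|<1$. Fix an alphabet containing the $a_i$ and $a_i'$. From now on $G$ is a GUE matrix independent of $X$.

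\begin{proposition}\label{component}
For each $K\ge2$ there are $s_0>0$ and self-adjoint series $H_{ij}$ without $G$ with the following property. For $|\eps|\le s\le s_0$, put
\[
H':=H+\eps+\sum_{2\le i+j<K}s^i\eps^jH_{ij}.
\]
Then $(X,G)$ can be coupled with a copy $\widetilde X$ of $X$ so that, w.e.p.,
\[
M\bigl(H(\widetilde X)+\eps\bigr)M^*=H'(X)+sG+\Boh(s^K)
\]
in operator norm, for some invertible matrix $M$. The constants are uniform in $s$ and $\eps$.
\end{proposition}
\begin{proof}
\emph{Operations on series.} Series are closed under products, adjoints, $\tr$, and differentiation along vector fields whose components are series. Differentiation costs only a factor proportional to the length, which is absorbed by decreasing $\varrho$. For an orthonormal basis $(e)$ of the Hermitian matrices we have
\[
\sum_eeZe=(\Tr Z)I,\qquad\sum_ee\Tr(eZ)=Z.
\]
Consequently, $n\nabla_G$ maps scalar series to series, and $n^{-2}\dv_X$ maps tuples of series to scalar series. The Laplacian $\mathcal L:=n^{-1}\Delta_G$ also preserves series. In the last two operations, a contraction within one word splits that word, and a contraction between two words joins them and produces a factor $y$.

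Since $\mathcal L$ lowers the degree in $G$, the operators $e^{\pm\mathcal L/2}$ act on series as finite sums. The expectation over $G$ is $\E_Gf=(e^{\mathcal L/2}f)|_{G=0}$. Moreover,
\[
G\cdot\nabla_G-\mathcal L=e^{-\mathcal L/2}(G\cdot\nabla_G)e^{\mathcal L/2}.
\]
Hence, if $f$ is a real scalar series with $\E_Gf=0$, there is a real scalar series $\hat f$ with $(G\cdot\nabla_G-\mathcal L)\hat f=f$.

\emph{One step.} Let $R$ be a self-adjoint series with $\E_GR=0$. Then $\sum_{r\ge0}\mathcal E^r[R]$ is a series, because $\sum|c_i|<1$. Apply \eqref{almost} to it and take self-adjoint parts. We obtain self-adjoint series $v=(v_1,\dots,v_d)$ and a series $\Xi$ with
\begin{equation}\label{solve}
R=DP[v]+\Xi H+H\Xi^*.
\end{equation}
The $v_j$ are linear in $R$, with coefficients depending only on $X$. So $\E_Gv=0$, and the scalar series
\[
f:=n^{-2}\bigl(\dv_Xv-n\,v\cdot\nabla\Tr V\bigr)
\]
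also satisfies $\E_Gf=0$. Put $w:=n\nabla_G\hat f$. Then $n^{-2}(\dv_Gw-n\,w\cdot G)=-f$. Thus the vector field $(v,w)$ is divergence free for the joint density of $(X,G)$, and its flow $\phi_\mu$ preserves that measure.

Let $\cU_\delta$ be the set where $\|G\|<3-\delta$ and $\|a(X)\|<1-\delta$ for all letters $a$. It has exponential probability if $\delta$ is small. The vector field is bounded in operator norm. So, for small $|\mu|$, $\phi_\mu$ maps $\cU_\delta$ injectively into $\cU_{\delta-C|\mu|}$.

\emph{Iteration.} Call a function $\mathbf H$ on $\cU_\delta$ admissible if, up to $\Boh(s^K)$, it is a polynomial in $(s,\eps)$ with self-adjoint series as coefficients and with constant term $H$. For a monomial $\mu=s^i\eps^j\neq1$, consider
\[
\mathbf H\ \longmapsto\ (1-\mu\Xi)\,(\mathbf H\circ\phi_\mu)\,(1-\mu\Xi)^* .
\]
By Taylor's formula along the flow, the result is admissible on a slightly smaller set. By \eqref{solve} and $DH=-DP$, the coefficient of $\mu$ decreases by $R$. All other changes have higher total degree in $(s,\eps)$.

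Start from $H+\eps$, and take $\mu=s$, $R=-G$. The terms of degree at most one become $H+\eps+sG$. Then go through the monomials $\mu$ of degree $2,\dots,K-1$ in order of degree. If the current coefficient of $\mu$ is $R'$, take $R=R'-\E_GR'$. This replaces the coefficient by $\E_GR'$, which does not involve $G$.

After finitely many steps we reach $H'+sG+\Boh(s^K)$. Let $\widetilde X$ be the $X$-component of the image of $(X,G)$ under the composed flows. These preserve the measure on a set of exponential probability. So $\widetilde X$ can be defined off that set in such a way that it has exactly the law \eqref{model}. The product $M$ of the factors $1-\mu\Xi$ is invertible for small $s_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Fix $m\ge1$ and $t_0\ge1$, and put $J:=4(m+1)$. Below, $\chi\ge1$ is an integer that depends only on $m$ and is enlarged finitely many times. With its final value, put $K:=100\chi(m+3)$. For a large power of two $N$, put $s:=N^{-1/(100\chi)}$. Then
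\begin{equation}\label{scales}
s^{-\chi}=N^{1/100},\qquad s^K=N^{-m-3}.
\end{equation}
Multiplicative constants may depend on $K$. The exponent $\chi$ does not, because the exponents in Proposition~\ref{global} do not depend on the series. So the choice is not circular.

We use Biane's description \cite{Biane} of the free convolution of a compactly supported law $\nu$ with the semicircle law. Put $f_\nu(z):=z+\int(z-a)^{-1}\ud\nu(a)$. The density at $v$ is $\pi^{-1}\operatorname{Im}z$ if $f_\nu(z)=v$ for some $z$ in the upper half-plane, and zero otherwise. If $f_\nu$ has a critical point to the right of the support of $\nu$, the critical value is the right endpoint of the convolution.

\paragraph{Step 1: the saddle point.}
Take $H'$ from Proposition~\ref{component}, and put $W:=H'|_{\eps=y=0}$. As $s$ varies, $W$ stays in a bounded subset of a finite-dimensional space of series. At $z=s^8-e_W/s$, Proposition~\ref{global}(c) with $\eta=s^9$ gives
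\[
\tau\bigl((z+W(x)/s)^{-2}\bigr)\ge\frac{s^{63/4}}{4s^{16}}>1 .
\]
Hence there is a larger number $z_0$ for which $\mathsf R:=(z_0+W(x)/s)^{-1}$ satisfies
\[
0\le\mathsf R\le s^{-8},\qquad\tau(\mathsf R^2)=1 .
\]
Define
\[
\omega:=\tau(\mathsf R^3)^{-1/3}\in[s^{8/3},1],\qquad\kappa_N:=\frac\omega s\,\tau\bigl(\mathsf R^2\,\partial_\eps H'(x)\bigr)\Big|_{\eps=y=0}.
\]
Since $\partial_\eps H'=1+\Boh(s)$, we have
\begin{equation}\label{kappaN}
s^2\le\kappa_N\le2/s .
\end{equation}

Next, fix $s$ and let $n\to\infty$ in Proposition~\ref{component}, with $\eps=\pm s^K$. With probability tending to one, $H+\eps$ is positive definite for the upper sign and has a negative eigenvalue for the lower sign. So the limit of $\min\spec(W(X)+sG)$ is $\Boh(s^K)$. The pair $(X,G)$ is itself a convex model. By Corollary~\ref{cor:strong} and asymptotic freeness, this limit is the edge of a free convolution, namely $-s(z_0+\tau(\mathsf R))$. Therefore
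\begin{equation}\label{centre}
z_0+\tau(\mathsf R)=\Boh(s^{K-1}).
\end{equation}

\paragraph{Step 2: the random Taylor coefficients.}
Let $n\in[N,4N]$, $\eps=un^{-2/3}$ and $t=\kappa_Nu$, where $|u|,|t|\le t_0$. We have $\lambda_k\le b+\eps$ exactly when $H+\eps$ has fewer than $k$ negative eigenvalues. Use Proposition~\ref{component}, Sylvester's law of inertia and the symmetry $G\mapsto-G$. Up to an exponentially small error, $\PP(\lambda_k\le b+\eps)$ lies between the two probabilities that $X\in\cU$ and $A_\pm+G$ has fewer than $k$ positive eigenvalues, where
\[
A_\pm:=-H'(X)/s\pm Cs^{K-1}.
\]

By Proposition~\ref{global}(b), outside an event of probability $\Boh(N^{-2m-4})$ we have $X\in\cU$ and $W(X)\ge e_W-s^9/4$. There $(z_0+W(X)/s)^{-1}=h(W(X))$, for a smooth function $h$ with $\|h\|_{C^l}=\Boh(s^{-9(l+1)})$ for every $l$. The resolvent expansion in $(H'-W)/s$ gives, for $j\le J+2$,
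\begin{equation}\label{gexp}
\tr(z_0-A_\pm)^{-j}=\sum_{a+l\le2m+4}\eps^an^{-2l}g_{jal}+\Boh(N^{-m-2}).
\end{equation}
Each $g_{jal}$ is a linear combination of traces of the type in Proposition~\ref{global}(a), with coefficients $\Boh(s^{-\chi})$.

For fixed $s$, these traces are defined on $\cU$ in every dimension $n$. Let $\bar g_{jal}$ be their limits, and put
\[
Z_{jal}:=n(g_{jal}-\bar g_{jal})\mathbf 1_\cU .
\]
The function $ng_{jal}$ is $\Boh(s^{-\chi}\sqrt n)$-Lipschitz on $\cU$, and $\E Z_{jal}=\Boh(s^{-\chi}/n)$ by Proposition~\ref{global}(a). By \eqref{conc}, every $L^p$ norm of $Z_{jal}$ is $\Boh(s^{-\chi})$, uniformly in $n$.

By Proposition~\ref{global}(a) again, the mean of a product of $r<J$ such variables is $n^r$ times an expansion in $n^{-2}$. It stays bounded as $n\to\infty$, so positive powers of $n$ are absent:
\begin{equation}\label{moments}
\E[Z_{(1)}\cdots Z_{(r)}]=\sum_{\substack{0\le i\le m\\ i\equiv r\ (\mathrm{mod}\ 2)}}\beta_in^{-i}+\Boh(s^{-\chi}n^{-m-1}),\qquad\beta_i=\Boh(s^{-\chi}).
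\end{equation}

Insert \eqref{gexp} in \eqref{theta}. We have $\bar g_{j00}=\tau(\mathsf R^j)$ and $\omega\bar g_{110}=-\kappa_N$. So, by Step 1, the leading terms of $\theta_1,\theta_2,\theta_3$ cancel. Up to $\Boh(N^{-m-1})$, each $\theta_j$ is then a polynomial in $n^{-1/3}$, $t$ and the $Z$'s. It is divisible by $n^{-1/3}$ and has coefficients $\Boh(s^{-\chi})$. Under
\begin{equation}\label{parity}
(n^{-1/3},Z)\mapsto(-n^{-1/3},-Z)
\end{equation}
it is multiplied by $(-1)^{j+1}$. If we write $*$ for constants and omit multiples of $n^{-1}$, then
\begin{equation}\label{leading}
\begin{gathered}
\theta_1=*\,Z_{100}n^{-1/3}+*\,t^2n^{-2/3},\qquad\theta_2=*\,tn^{-1/3}+*\,Z_{200}n^{-2/3},\\
\theta_3=*\,tn^{-2/3},\qquad\theta_4=*\,n^{-1/3},\qquad\theta_5=*\,n^{-2/3},\qquad\theta_j=0\quad(j\ge6).
\end{gathered}
\end{equation}

\paragraph{Step 3: averaging.}
Outside another event of probability $\Boh(N^{-2m-4})$, all $|Z_{jal}|\le N^{1/50}$. Proposition~\ref{source} then applies conditionally on $X$, with $\gamma=n^{-1/4}$ and error $\Boh(N^{-m-1})$. By Proposition~\ref{virasoro}, the sum in \eqref{sourceexp} is, to the same accuracy, a polynomial in $n^{-1/3}$ and the $Z$'s that is invariant under \eqref{parity}. Its coefficients are differential operators applied to $\av1$.

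Take the expectation over $X$, and remove the exceptional events by the Cauchy--Schwarz inequality. By \eqref{moments} and the invariance, only even powers of $n^{-1/3}$ remain. Cauchy's formula in $\xi$, as in \eqref{Fk}, now gives
\begin{equation}\label{window}
\PP(\lambda_k\le b+un^{-2/3})=F_k(\kappa_Nu)+\sum_{j=1}^m(\cD_{j,N}F_k)(\kappa_Nu)\,n^{-\frac{2j}3}+\Boh\bigl(N^{-\frac{2m}3-\frac12}\bigr)
\end{equation}
for $n\in[N,4N]$ and $|u|,|\kappa_Nu|\le t_0$.

The operators $\cD_{j,N}$ do not depend on $n$ or $k$, and their coefficients are $\Boh(N^{1/100})$. They lie in a fixed finite-dimensional space of operators with polynomial coefficients and no term of order zero. By \eqref{leading} and \eqref{moments}, $\cD_{1,N}\av1$ is a linear combination of
\[
t^2\av{p_1},\quad\av{p_1^2},\quad t^2\av{p_2^2},\quad t\av{p_2p_4},\quad\av{p_4^2},\quad t\av{p_3},\quad\av{p_5}.
\]
By \eqref{low}, we may take $\cD_{1,N}$ in the span of $t^2\partial_t$ and $\partial_t^2$.

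\paragraph{Step 4: convergence of the coefficients.}
For $n\in[2N,4N]$, \eqref{window} holds with both $N$ and $2N$, and the left-hand sides agree. Take $k=1$ and $u=s/4$, which is allowed by \eqref{kappaN}. Then $F_1(\kappa_Nu)-F_1(\kappa_{2N}u)=\Boh(N^{-1/2})$. Since $F_1'>0$ on $[0,1]$, we get $\kappa_N-\kappa_{2N}=\Boh(N^{-1/3})$. So $\kappa_N=\kappa+\Boh(N^{-1/3})$ for some $\kappa$. By \eqref{kappaN} we have $\kappa_N\ge N^{-1/50}$, and hence $\kappa>0$.

As $t_0$ is arbitrary, \eqref{window} now holds for $u$ in any compact set. The difference of its right-hand sides for $N$ and $2N$, without the error terms, is a polynomial of degree at most $m$ in $(n/N)^{-2/3}$. It is $\Boh(N^{-2m/3-1/2})$ for all $n\in[2N,4N]$. Interpolating at $m+1$ well-separated values of $n$ gives
\[
(\cD_{j,N}F_k)(\kappa_Nu)-(\cD_{j,2N}F_k)(\kappa_{2N}u)=\Boh\bigl(N^{-\frac{2(m-j)}3-\frac12}\bigr).
\]
This is summable over powers of two. So the coefficients in \eqref{window} converge locally uniformly, and replacing them by their limits does not change the order of the error.

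Since $\kappa_N\to\kappa>0$, the functions $\cD_{j,N}F_k$ converge for every $k$. By finite dimensionality, $\cD_{j,N}$ converges to an operator $\cD_j$ of the same form, modulo operators that annihilate every $F_k$. This proves \eqref{first}, and \eqref{expansion} with error $\Boh(n^{-2m/3-1/2})$. The number $\kappa$ and the functions $\cD_jF_k$ are determined by the expansion, so they do not depend on $m$. Using $m+1$ in place of $m$ gives the stated error.

\paragraph{Step 5: identification of $\kappa$.}
Let $\delta\in[1/(2N),1/N]$ and $\eps=-\delta$. Let $\nu$ be the spectral distribution of $-H'(x)/s$ at $y=0$, and let $\tilde\nu$ be its free convolution with the semicircle law. Count negative eigenvalues in Proposition~\ref{component} and let $n\to\infty$. This gives
\[
\mu_P([b-\delta,b])\ge\tilde\nu([Cs^{K-1},\infty)),\qquad\mu_P((b-\delta,b])\le\tilde\nu([-Cs^{K-1},\infty)).
\]
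By Step 1 and Taylor's formula, for complex $\zeta=\Boh(\sqrt\delta)$,
\[
\omega f_\nu(z_0+\omega\zeta)=\kappa_N\delta+\zeta^2+\Boh(s^{-\chi}\delta^{3/2}).
\]
The error is $o(\delta)$. Apply Biane's description and Rouch\'e's theorem to the image of $\tilde\nu$ under $v\mapsto\omega v$. Its right endpoint is $\kappa\delta(1+o(1))$, and its density is $\pi^{-1}(\kappa\delta-v)_+^{1/2}+o(\sqrt\delta)$ for $v=\Boh(\delta)$. Since $s^{K-1}=o(\delta)$, integration gives \eqref{kappa}. Theorem~\ref{main} is proved. \qed

\subsection{Proof of Theorem~\ref{criterion}}
Let $\mathcal I\subset\fB$ be the right ideal generated by the $\partial_jP(x)$, $H\otimes1$ and $1\otimes H$; we suppress the argument $x$. Then $P$ is regular exactly when $\mathcal I$ contains an invertible element. Let $\mathcal P$ be the separable Banach space of self-adjoint power series with $\|P\|_\Lambda<\infty$. The maps $P\mapsto b$, $P\mapsto H$ and $P\mapsto\partial_jP\in\fB$ are continuous on $\mathcal P$. So all our definitions extend to $\mathcal P$, and regularity is an open condition there.

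(a) We prove this for $P\in\mathcal P$. Let $\varphi$ be the ground state, with GNS representation $\pi$ and cyclic vector $v$. By softness there is $j$ such that, writing $\partial_jP=\sum_iW_i\otimes W_i'$, we have $\sum_i\varphi(W_ih_jW_i')\ne0$. This number is the trace of $\pi(h_j)$ against the trace-class operator $\sum_i\pi(W_i')vv^*\pi(W_i)$. That operator is therefore nonzero. Since $v$ is cyclic, there are $a,a'\in\fA$ with
\[
\varsigma:=\sum_i\varphi(W_ia)\varphi(a'W_i')\ne0 .
\]

Put $e_r:=(1-H/(1+\|H\|))^r$. We claim that $\|e_r(Q-\varphi(Q))e_r\|\to0$ as $r\to\infty$, for every $Q\in\fA$. It suffices to treat $Q=Q^*$ with $\varphi(Q)=0$. Choose states $\psi_r$ with $|\psi_r(e_rQe_r)|=\|e_rQe_r\|$. The positive functionals $\psi_r(e_r\,\cdot\,e_r)$ have norm at most one, and their values at $H$ tend to zero. Every weak-$*$ limit point is therefore a multiple of $\varphi$, and so vanishes at $Q$. This proves the claim.

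Since $1-e_r$ is divisible by $H$, we have $1\otimes1-e_r\otimes e_r\in\mathcal I$. As $\mathcal I$ is a right ideal, $(e_r\otimes e_r)T\in\mathcal I$ whenever $T\in\mathcal I$. Taking $T=\partial_jP\,(ae_r\otimes e_ra')$, we find that $\mathcal I$ contains
\[
\sum_ie_rW_iae_r\otimes e_ra'W_i'e_r=\varsigma\,e_{2r}\otimes e_{2r}+o(1),
\]
by the claim and dominated convergence. Hence $\mathcal I$ contains $\varsigma\,1\otimes1+o(1)$, which is invertible for large $r$.

(b) Openness was noted above. Let $P$ have a soft edge. Changing the sign of $h$ if necessary, $Q:=DP[h]$ satisfies $\varphi(Q)>0$ for some ground state $\varphi$. The function $P\mapsto b$ is continuous and convex on $\mathcal P$, and every ground state is a subgradient of it. By Mazur's theorem \cite{Phelps}, a continuous convex function on a separable Banach space has a unique subgradient on a dense set. So for every $\delta>0$ there is $P'\in\mathcal P$ with a unique ground state $\varphi'$ and with $\|P'-P-\delta Q\|_\Lambda\le\delta^2$.

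From $\varphi'(P')\ge\varphi(P')$ and $\varphi'(P)\le\varphi(P)$ we get $\varphi'(Q)\ge\varphi(Q)-2\delta$. Also $\|DP'[h]-Q\|=\Boh(\delta)$. Thus the edge of $P'$ is simple and soft for small $\delta$, and $P'$ is regular by (a). By openness, so are its truncations of high degree. These are polynomials arbitrarily close to $P$.

(c) For $P=X_1+Q$ we have $\partial_1P=1\otimes1$. For $P=QX_1Q^*$, the ideal $\mathcal I$ contains $\partial_1P\,(X_1Q^*\otimes QX_1)=P\otimes P$. Since $P=b-H$, it also contains $b^2\,1\otimes1$. \qed

\end{document}
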